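# The Fleming–Viot selection principle for population processes, and its sharp finite-size correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A killed Markov chain may have a continuum of quasi-stationary distributions (QSDs). The selection principle predicts that the stationary $N$-particle Fleming–Viot system chooses the minimal one as $N\to\infty$. Assuming only that killing is slow at infinity, we prove ergodicity, tightness and selection of the extremal extinction rate. We then prove the full principle for chains with bounded rates, for $\lambda$-recurrent chains and for birth–death chains, and we show that it can fail without a further assumption. For the biased random walk, where convergence itself was open, we determine the stationary extinction rate up to $O(\log^{-3}N)$. The answer contains the cut-off $\log N+3\log\log N$ that Brunet, Derrida, Mueller and Munier predicted for noisy fronts.

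## 1. Introduction

### 1.1 Setting

Let $X$ be an irreducible, non-explosive Markov chain on a countably infinite set $E$. It has jump rates $Q(x,y)$ and is killed at rate $\kappa(x)\ge0$, with $\kappa\not\equiv0$. The total rates $Q(x)=\kappa(x)+\sum_yQ(x,y)$ are finite, but neither they nor $\kappa$ need be bounded. Let $\tau$ be the killing time, and put
$$P_tf(x)=\mathbb E_x[f(X_t);t<\tau],\qquad Lf(x)=\sum_yQ(x,y)(f(y)-f(x))-\kappa(x)f(x).$$

A QSD is a probability measure $\nu$ with $\nu P_t=e^{-\lambda t}\nu$. Its rate $\lambda$ is at most
$$\lambda_*=\liminf_{t\to\infty}-\tfrac1t\log\mathbb P_x(\tau>t).$$
This number is finite, and it is independent of $x$ because $\mathbb P_x(\tau>t)\ge c_{xy}\mathbb P_y(\tau>t)$. We call a QSD *minimal* if $\lambda=\lambda_*$. Such a QSD has the smallest mean extinction time among all QSDs.

The Fleming–Viot system $\xi_t=(\xi_t^1,\dots,\xi_t^N)$ consists of $N$ independent copies of $X$, except that a killed particle is reborn at the position of another particle, chosen uniformly. Write $\mathcal L$ for its generator and $m=\frac1N\sum_i\delta_{\xi^i}$. Then
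$$\mathcal L\,m(f)=m(Lf)+\frac1{N(N-1)}\sum_{i\ne j}\kappa(\xi^i)f(\xi^j).\tag{1}$$
When the system is ergodic, $m^N$ denotes its stationary empirical measure and $\lambda_N=\mathbb E\,m^N(\kappa)$ its extinction rate per particle.

### 1.2 Previous results

Champagnat and Villemonais [7] introduced a non-linear Lyapunov criterion on $\mu(LV)+\mu(\kappa)\mu(V)$, the mean-field form of (1). It yields a unique QSD that attracts all initial laws uniformly. Many basic population models lie outside this regime and have infinitely many QSDs. For these, $m^N$ is expected to converge to the minimal one [1, 11].

With infinitely many QSDs, this was known in the following cases:

- subcritical Galton–Watson processes with exponential moments [1];
- birth–death chains, and processes with bounded killing, under strong Lyapunov conditions [8, 17];
- Brownian motion with constant drift on the half-line (Tough [15]).

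The biased random walk is posed as an open problem in [1] and is left open in [15]. Its particle system was known to be ergodic [2].

For this walk, Brunet and Derrida [5] recently obtained a correction of order $\log^{-2}N$ to the extinction rate from a non-rigorous cut-off approximation. For noisy travelling waves, Brunet, Derrida, Mueller and Munier [6] predicted that $\log N$ should be replaced by $\log N+3\log\log N$. The first-order correction to the speed is proved in [3, 14]. The second-order term appears in [4], for branching Brownian motion with absorption, and in [13], for $N$-particle branching Brownian motion on the time scale $\log^3N$ from prepared initial data. To my knowledge it has not been established for the long-time speed of these fixed-size models.

### 1.3 Results

Below, $x\to\infty$ means that $x$ leaves every finite set. Put
$$s_\infty(t)=\liminf_{x\to\infty}\mathbb P_x(\tau>t),\qquad \lambda_\infty=\limsup_{t\to\infty}-\tfrac1t\log s_\infty(t).$$
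Our hypothesis is
$$\lambda_\infty<\lambda_*.\tag{H}$$
It contains the classical condition of Ferrari, Kesten, Martínez and Picco [10] for the existence of a QSD:
$$s_\infty\equiv1\quad\text{and}\quad\lambda_*>0.\tag{FKMP}$$
It also covers multi-type examples for which (FKMP) fails. For instance, take two independent biased walks with decay rates $\lambda_1,\lambda_2>0$, killed when either hits $0$. Then $\lambda_\infty=\max(\lambda_1,\lambda_2)$ and $\lambda_*=\lambda_1+\lambda_2$.

**Theorem 1.** *Assume (H).*

*(a) The system is ergodic for all large $N$, and for all $N\ge2$ under (FKMP).*

*(b) We have $\lambda_N\to\lambda_*$. The laws of $m^N$ are tight on the space of probability measures on $E$ with the total variation distance. Every limit point $\mu$ satisfies $-\frac1t\log\mathbb P_\mu(\tau>t)\to\lambda_*$ almost surely.*

*(c) Every limit point is almost surely a minimal QSD in each of the following cases:*

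- *(i) $\sup_xQ(x)<\infty$;*
- *(ii) $X$ is $\lambda_*$-recurrent, that is, $\int_0^\infty e^{\lambda_*t}P_t(x,x)\,dt=\infty$;*
- *(iii) $X$ is a birth–death chain on $\{1,2,\dots\}$, with arbitrary $\kappa$.*

*In cases (ii) and (iii) the minimal QSD is unique, so $m^N$ converges to it in probability.*

**Corollary 2.** *Let $X$ be a birth–death chain killed only from state $1$. If $X$ has a QSD, then the system is ergodic for all $N\ge 2$, and $m^N$ converges in probability to the minimal QSD.*

**Theorem 3.** *Let $X$ jump up at rate $p$ and down at rate $q>p$, and be killed on hitting $0$. Then $m^N$ converges in probability to $\nu(x)\propto x(p/q)^{x/2}$, and*
$$\lambda_N=(\sqrt q-\sqrt p)^2+\frac{\pi^2\sqrt{pq}\,\log^2(q/p)}{4(\log N+3\log\log N)^2}+O\Big(\frac1{\log^3N}\Big).$$

**Theorem 4.** *There are a chain satisfying (FKMP), killed only from one state, and a sequence $N_k\to\infty$ such that every limit point of $m^{N_k}$ fails to be a QSD with positive probability.*

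Thus Theorem 1(c) needs an assumption beyond (H).

Hypothesis (H) cannot simply be dropped either. Let $Q(1,2)=1$ and $\kappa(1)=0$. For $x\ge2$ let $Q(x,x+1)=\kappa(x)=2$ and $Q(x,x-1)=1$. This chain has a QSD by [9, Section 5]. However, $\sum_i2^{-\xi^i_t}$ is a martingale until a particle hits $1$, so the system is transient for every $N$.

**Sources of ideas.** The martingale in Lemma 5 is due to Villemonais [16]. Using it to bound $\lambda_N$ from below, and identifying limits through their mean killing rate, is Tough's idea [15]. His argument needs the domain of attraction of the minimal QSD, which we replace by rigidity results for stationary orbits of the conditioned flow. Sine weights in a strip are standard [4], as are McKean's product martingales, used in Section 6. The main new tool for Theorem 3 is the Lyapunov function of Section 5.3.

## 2. Preliminaries

Suppose $F\ge0$ and $\mathcal LF\le g$ with $g$ bounded. Dynkin's formula gives $0\le F(\xi)+\int_0^t\mathbb E_\xi g(\xi_s)\,ds$. Hence, for an ergodic system,
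$$\mathbb E\,g\ge0\quad\text{in stationarity}.\tag{2}$$

Let $D_t$ be the number of deaths up to time $t$. Put
$$\iota_N=-N\log(1-1/N),\qquad J_t=\iota_ND_t/N,\qquad \Phi_t\mu=\frac{\mu P_t}{\mu P_t1},\qquad s(t)=\inf_xP_t1(x).$$
Note that $\iota_N\to1$ and $s(t)\ge s(1)^{\lceil t\rceil}$.

**Lemma 5.** *Suppose $s(1)>0$. Then for every $t$ and $x$:*

*(a) the system does not explode, and $\sup_{N,\xi}\mathbb E_\xi J_t^2<\infty$;*

*(b) $\mathbb E_\xi e^{-J_t}=m_0P_t1$, and $\liminf_{u\to\infty}\mathbb E_\xi J_u/u\ge\lambda_*$;*

*(c) uniformly in $\xi$, as $N\to\infty$,*
$$\mathbb E_\xi|J_t+\log m_0P_t1|\to0,\qquad \mathbb E_\xi|m_t(x)-\Phi_tm_0(x)|\to0.$$

*Proof.* Given the past, each life of a particle lasts longer than $t$ with probability at least $s(t)$. The number of its deaths before $t$ is therefore dominated by a geometric variable. This gives (a).

For $f:E\to[0,1]$ let $g_u=P_{t-u}f$ and $M_u=e^{-J_u}m_u(g_u)$. Write $S=\sum_jg_u(\xi^j)$. When particle $i$ dies, the mean new value of $NM$ is
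$$e^{-J}\Big(1-\frac1N\Big)\frac N{N-1}\big(S-g_u(\xi^i)\big)=e^{-J}\big(S-g_u(\xi^i)\big).$$
Since $\partial_ug_u=-Lg_u$, the process $M$ is a bounded martingale. Taking $f=1$ and using Jensen's inequality gives (b).

A death changes $M$ by at most $2/N$. During one life, $g_u(\xi_u^i)$, set to $0$ at death, is a $[0,1]$-valued martingale. Its squared jumps therefore have total conditional mean at most $1$. There are $N+D_t$ lives, so
$$\mathbb E_\xi(M_t-M_0)^2\le (N+5\,\mathbb E_\xi D_t)/N^2\le C_t/N.$$
Together with $m_0P_t1\ge s(t)$ and (a), this gives (c). ∎

## 3. Proof of Theorem 1(a) and (b)

By (H) there are $t\ge1$, $a<\lambda_*$ and a finite set $K$ such that
$$P_t1\ge e^{-at}\quad\text{outside }K.\tag{3}$$
In particular $s(1)>0$.

**Step 1: ergodicity.** Fix $a'\in(a,\lambda_*)$. By Lemma 5(c), for large $N$ we have $\mathbb E_\xi J_t\le a't$ whenever $\xi$ has no particle in $K$. Under (FKMP) this holds for any given $N\ge2$ after enlarging $K$, because $\mathbb E_\xi(1-e^{-J_t})$ is then small and $J_t$ is bounded in $L^2$.

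Fix such an $N$ and a starting configuration. By Lemma 5(a) and (b), the probability that $K$ is occupied at time $nt$ has positive lower Cesàro limit. Fix $o$ with $\kappa(o)>0$. A particle starting in $K$ sits at $o$ throughout $[t/2,t]$ with probability bounded below. So the probability that $o$ is occupied has lower time average $\delta>0$.

Let $\chi(x)=1-\mathbb E_xe^{-\varepsilon\tau}$, so that $L\chi=-\varepsilon(1-\chi)\ge-\varepsilon$. Apply Dynkin's formula to $m(\chi)\in[0,1]$ and use (1). It follows that the probability of
$$\{\exists\, i\ne j:\ \xi^i=o,\ \chi(\xi^j)>1/2\}$$
has upper time average at most $2N^2\varepsilon/\kappa(o)$. For small $\varepsilon$, the probability of
$$\mathcal A=\{\exists\, i:\ \xi^i=o\text{ and }\chi(\xi^j)\le1/2\text{ for all }j\ne i\}$$
therefore has lower time average at least $\delta/2$.

If $\chi(x)\le1/2$, then $\mathbb P_x(\tau\le R)\ge1/4$ with $R=\varepsilon^{-1}\log4$. Starting from $\mathcal A$, the following thus has probability bounded below: up to time $R$ particle $i$ does not move, while every other particle dies, is reborn on $i$, and stays there. So the state $(o,\dots,o)$ has positive lower time average. The system is irreducible, hence positive recurrent.

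In stationarity $\mathbb EJ_u=u\,\iota_N\lambda_N$. The function $\xi\mapsto\mathbb E_\xi J_1$ is bounded, so Lemma 5(b) gives
$$\iota_N\lambda_N\ge\lambda_*.\tag{4}$$

**Step 2: tightness.** The sub-probability measures on $E$ form a compact set under pointwise convergence. Take a subsequence along which $m^N\to\mu$ in law, and realize this convergence almost surely. For every $u>0$,
$$\liminf_N m^NP_u1\ge\mu P_u1+(1-|\mu|)s_\infty(u).$$
Lemma 5(c) gives $u\,\iota_N\lambda_N=-\mathbb E\log m^NP_u1+o(1)$. Therefore
$$\limsup_N\lambda_N\le\mathbb E\Big[-\frac1u\log\big(\mu P_u1+(1-|\mu|)s_\infty(u)\big)\Big].$$
The integrand is bounded uniformly in $u\ge1$. Let $u\to\infty$ along a sequence on which $-\frac1u\log P_u1(o)\to\lambda_*$. By the reverse Fatou lemma,
$$\limsup_N\lambda_N\le\lambda_*\,\mathbb P(|\mu|=1)+\lambda_\infty\,\mathbb P(|\mu|<1).$$
With (4) and (H), this forces $|\mu|=1$ almost surely and $\lambda_N\to\lambda_*$. By Scheffé's lemma, $m^N\to\mu$ in total variation. Lemma 5(c) now shows that, for all $u$,
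$$\Phi_u\mu\overset{d}=\mu,\qquad -\mathbb E\log\mu P_u1=\lambda_*u.\tag{5}$$

**Step 3: an eternal solution.** By (5) and Kolmogorov's extension theorem, there is a stationary process $(\mu_t)_{t\in\mathbb R}$ with $\mu_0=\mu$ and $\mu_{t+s}=\Phi_s\mu_t$. Define $j_0=0$, $j_{t+s}-j_t=-\log\mu_tP_s1$, and $u_t=e^{-j_t}\mu_t$. Then
$$u_{t+s}=u_tP_s,\qquad u_t(x)>0,\qquad\mathbb Ej_t=\lambda_*t.$$
By Birkhoff's theorem, $j_t/t$ has a common almost sure limit as $t\to\pm\infty$, and this limit has mean $\lambda_*$. It is at most $\lambda_*$, because $e^{-j_t}\ge\mu(o)P_t1(o)$ for $t\geq 0$. Hence
$$j_t/t\to\lambda_*\quad\text{a.s. as }t\to\pm\infty.\tag{6}$$
This proves (b). It also shows that $\mu$ is minimal whenever it is a QSD. ∎

## 4. Proof of Theorem 1(c) and Corollary 2

For $s>0$ set
$$Y_s(x)=\log\frac{u_{-s}(x)}{u_0(x)}-\lambda_*s=(-j_{-s}-\lambda_*s)+\big(\log\mu_{-s}(x)-\log\mu_0(x)\big).$$
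The first bracket is bounded and centred. The second is bounded above, since $u_0(x)\ge e^{-Q(x)s}u_{-s}(x)$. It is also a difference of two identically distributed variables. Truncate both from below at $-M$, and apply monotone convergence to the positive and negative parts of their difference. This gives
$$\mathbb E\,Y_s(x)=0.\tag{7}$$

**Case (i).** Let $C=\sup_xQ(x)$ and $v_t=e^{Ct}u_t$. The matrix $L+C$ is nonnegative and bounded, so $\partial_t^nv_t=v_t(L+C)^n\ge0$ for all $n$. By Bernstein's theorem, as in the theory of ancient solutions of the heat equation,
$$v_{-s}(x)=\int e^{-zs}\rho_x(dz)\qquad(s\ge0)$$
for some measure $\rho_x$ on $[0,\infty)$. Put $\rho=\sum_x\rho_x$. Then
$$-Cs-j_{-s}=\log\int e^{-zs}\rho(dz).$$
This function of $s$ is convex, and strictly convex unless $\rho$ is a point mass. Its expectation is linear, so $\rho$ is almost surely a point mass. Every $\rho_x$ is then a multiple of $\rho$. Hence $\mu_{-s}=\mu_0$ for all $s\geq 0$, and $\mu$ is a QSD.

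**Case (ii).** Let $F_x$ be the defective law of the first return time to $x$. It has a positive density on $(0,\infty)$. By the renewal equation, $\lambda_*$-recurrence implies $\int e^{\lambda_*s}F_x(ds)\ge1$. The renewal decomposition also gives
$$P_t(y,x)\ge\int_0^tP_{t-s}(y,x)F_x(ds).$$
Integrating against $u_{-t}(dy)$ and letting $t\to\infty$, we get $u_0(x)\ge\int u_{-s}(x)F_x(ds)$. By (7) and Jensen's inequality,
$$1\ge\int\mathbb E\big[e^{Y_s(x)}\big]e^{\lambda_*s}F_x(ds)\ge\int e^{\lambda_*s}F_x(ds)\ge1.$$
Equality in Jensen's inequality gives $Y_s(x)=0$ almost surely, for almost every $s$ and every $x$. For these $s$ we have $\mu P_s=e^{-\lambda_*s}\mu$, and continuity extends this to all $s$. A $\lambda_*$-recurrent chain has only one $\lambda_*$-invariant measure up to scalars [12], so the minimal QSD is unique.

**Case (iii).** Let $P^{(n)}$ be the semigroup of the chain that is also killed on leaving $\{1,\dots,n\}$. Its generator is a symmetrizable tridiagonal matrix with eigenvalues $-\lambda_{n,1}>\dots>-\lambda_{n,n}$. By Perron–Frobenius, $\lambda_{n,1}$ decreases strictly to a limit $\bar\lambda\ge\lambda_*$. By symmetrizability, $P_s(1,y)\le C_ye^{-\bar\lambda s}$.

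We first show that $\bar\lambda=\lambda_*$. Take $t,a,K$ from (3) and put $z_n=e^{ant}\,\mathbb P_1(\tau>nt)$. Then $z_n\to0$, and (3) gives $z_{n+1}\ge z_n-Ce^{-(\bar\lambda-a)nt}$. Summing yields $z_n\le C'e^{-(\bar\lambda-a)nt}$, so $\lambda_*\ge\bar\lambda$.

For $r<t$, the forward equations on $\{1,\dots,n\}$ give
$$u_t(1)=\big(u_rP^{(n)}_{t-r}\big)(1)+Q(n+1,n)\int_r^tu_s(n+1)P^{(n)}_{t-s}(n,1)\,ds.$$
The first term tends to $0$ as $r\to-\infty$, by (6) and $\lambda_{n,1}>\lambda_*$. By Cramer's rule, the Laplace transform of $s\mapsto P_s^{(n)}(n,1)$ is a positive multiple of $\prod_k(z+\lambda_{n,k})^{-1}$; this is the classical passage-time factorization. Hence
$$u_t(1)=\int_{-\infty}^te^{-\lambda_{n,1}(t-s)}w_n(s)\,ds\quad\text{for some }w_n\ge0.$$
So $e^{\lambda_{n,1}t}u_t(1)$ is nondecreasing. Letting $n\to\infty$ gives $Y_s(1)\le0$, and then (7) gives $Y_s(1)=0$. By continuity, $u_t(1)=e^{-\lambda_*t}u_0(1)$ for all $t\le0$.

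The forward equation at $x$ determines $u_t(x+1)$ from $u_t(x)$, its derivative, and $u_t(x-1)$. By induction, $u_t=e^{-\lambda_*t}u_0$ for $t\le0$, so $\mu$ is a minimal QSD. The same recursion proves uniqueness. ∎

**Proof of Corollary 2.** The existence of a QSD implies $\lambda_*>0$. If $s_\infty\equiv1$, Theorem 1 applies.

Otherwise, monotonicity in $x$ gives $\inf_x\mathbb P_x(\tau\le t)>0$ for some $t$. Then $\sup_x\mathbb E_x\tau<\infty$, so the chain comes down from infinity. By [7, Theorem 3.1 and its proof], there are a bounded $V\ge0$ and a function $W\geq 0$ tending to infinity with $LV=-W$. Moreover $\Phi_t$ converges uniformly to the unique QSD $\nu$, whose rate is therefore $\lambda_*$. By (1),
$$\mathcal Lm(V)\le-m(W)+\kappa(1)\|V\|_\infty.$$
Foster's criterion gives ergodicity and $\sup_N\mathbb E\,m^N(W)<\infty$, hence tightness. By Lemma 5(c), every limit law is $\Phi_t$-invariant, so it equals $\delta_\nu$. ∎

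## 5. Proof of Theorem 3

Convergence of $m^N$ follows from Corollary 2. Put
$$\sigma=\sqrt{pq},\quad\theta=\tfrac12\log\frac qp,\quad\ell=\frac{\log N+3\log\log N}\theta,\quad\Lambda(z)=p+q-2\sigma\cos\frac\pi z.$$
Then $pe^\theta=qe^{-\theta}=\sigma$, $\lambda_*=p+q-2\sigma$ and $Ne^{-\theta\ell}\asymp\ell^{-3}$.

Let $n_x$ be the number of particles at $x$, and put $T_x=\sum_{y\ge x}n_y$ and $\beta=qn_1/(N-1)$. A particle outside site $1$ is duplicated at rate $\beta$, and a particle at site $1$ at rate at most $\beta$. Since $\lambda_N=(1-1/N)\,\mathbb E\beta$, it suffices to prove
$$\mathbb E\beta=\Lambda(\ell)+O(\ell^{-3}).$$
Throughout this section the system is stationary and $N$ is large. Constants $c,C>0$ depend only on $p$ and $q$.

### 5.1 An a priori estimate

**Lemma 6.** *With probability at least $1-C\ell^{-5}$,*
$$\beta\le\Lambda(\ell)+C\ell^{-3}\log\ell\qquad\text{and}\qquad T_x\ge cNxe^{-\theta x}\ \text{ for }1\le x\le\ell/4.\tag{8}$$

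*Proof.* Let $K=\ell^{60}$ and $r=\lfloor\theta^{-1}\log(N/K^3)\rfloor=\ell-O(\log\ell)$. Put $U_x=T_x+K$, with $U_0=U_1$, and
$$AU_x=pU_{x-1}+qU_{x+1}-(p+q)U_x.$$

*Removing the noise.* For $x\ge2$, $U_x$ increases by $1$ at rate $pn_{x-1}+\beta T_x$ and decreases by $1$ at rate $qn_x$. Stationarity of $\log U_x$ gives
$$\mathbb E\Big[(pn_{x-1}+\beta T_x)\log\Big(1+\frac1{U_x}\Big)\Big]=\mathbb E\Big[qn_x\log\frac{U_x}{U_x-1}\Big]\le q.$$
Hence $\mathbb E[U_{x-1}/U_x]\le C$. Define
$$\epsilon_x(t)=\log\frac{U_x(t)}{U_x(0)}-\int_0^t\frac{AU_x+\beta T_x}{U_x}\,ds.$$
For $x\ge2$ this is a martingale plus a drift. The rate of the drift and the rate of the predictable quadratic variation are both at most $CU_{x-1}/U_x^2$ in absolute value. This quantity has mean at most $C/K$. Also $\epsilon_1(t)=O(t/N)$. By the inequalities of Doob and Markov, with probability at least $1-C\ell^{-5}$,
$$\max_{x\le r+1}\ \sup_{t\le\ell^7}|\epsilon_x(t)|\le\ell^{-18},\qquad\int_0^{\ell^7}\sum_{x\le r}\frac{U_{x-1}}{U_x}\,ds\le\ell^{13}.$$
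We work on this event.

The functions $V_x(t)=U_x(t)\exp(-\epsilon_x(t)-\int_0^t\beta\,ds)$, with $V_0=V_1$, are absolutely continuous. For $x\le r$ they satisfy
$$\dot V_x=AV_x+\Big(\eta_x-\frac{\beta K}{U_x}\Big)V_x,\qquad\eta_x=\frac{AU_x}{U_x}-\frac{AV_x}{V_x}.\tag{9}$$
Here $|\eta_x|\le C\ell^{-18}U_{x-1}/U_x$, so $\int_0^{\ell^7}\max_{x\le r}|\eta_x|\,ds\le C\ell^{-5}$.

*A Perron vector.* For $k\le r$, let $A_k$ be $A$ on $\{1,\dots,k\}$ with boundary conditions $V_0=V_1$ and $V_{k+1}=0$. Choose $\alpha\in(0,\pi/(k+1))$ with $\sin(\alpha(k+1))=e^{-\theta}\sin(\alpha k)$. Then
$$\phi(x)=e^{-\theta x}s_x,\qquad s_x=\sin(\alpha(k+1-x)),$$
is a positive eigenvector of $A_k$ with eigenvalue $-\Lambda(\pi/\alpha)$.

Write $\pi/\alpha=k+1+a$, so that $s_x=\sin(\alpha(x+a))$. By concavity, $s_0=e^{-\theta}s_1\le e^{-\theta}(1+1/a)s_0$. Hence $0<a\le(e^\theta-1)^{-1}$, and
$$\phi(x)/\phi(1)\ge c\min(x,k+1-x)\,e^{-\theta x}.\tag{10}$$

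The matrix $G=\phi^{-1}(A_k+\Lambda(\pi/\alpha))\phi$ generates a birth–death chain on $\{1,\dots,k\}$ with rates $\sigma s_{x\pm1}/s_x$. Its reversible law $\varpi\propto s_x^2$ and its edge conductances are all at least $ck^{-3}$. By Cauchy–Schwarz, its spectral gap is at least $ck^{-4}$. Therefore
$$|e^{\ell^5G}(x,y)/\varpi(y)-1|\le C\ell^3e^{-c\ell}.\tag{11}$$

*Comparison.* Suppose $U_k\ge K^2$ throughout $[t-\ell^5,t]\subset[0,\ell^7]$. Then also $U_x\geq K^2$ there for all $x\le k$. The matrix $A_k$ has nonnegative off-diagonal entries. So deleting the last term of (9) on this interval, while keeping $V_{k+1}$ as a given source, changes $V_1(t),\dots,V_k(t)$ by factors $1+O(\ell^{-5})$. Up to such factors, Duhamel's formula gives
$$\frac{V(t)}\phi=e^{\ell^5G}g+\int_0^{\ell^5}w(s)\,e^{sG}\mathbf 1_{\{k\}}\,ds,\qquad g\ge0,\ w\ge0.$$
By (11), the first term is constant in $x$ up to a factor $1+O(\ell^{-5})$. The second is nondecreasing in $x$, because birth–death chains are stochastically monotone. Thus
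$$U_x(t)\ge(1-C\ell^{-5})\,U_1\,\phi(x)/\phi(1),\qquad x\le k.\tag{12}$$

*Induction.* By (10), inequality (12) gives $U_k(t)\ge cNe^{-\theta r}\ge cK^3$. Suppose this holds throughout $[t-1,t]$ and $k<r$. By (9),
$$\dot V_{k+1}\ge pV_k-(C+|\eta_{k+1}|)V_{k+1},$$
so $U_{k+1}(t)\ge c'K^3\ge K^2$. Since $U_1\ge K^2$ always, induction gives $U_k\ge K^2$ on $[(k-1)(\ell^5+1),\ell^7]$ for all $k\le r$. Hence (12) holds with $k=r$ at time $\ell^7$.

The second part of (8) now follows from (10). For the first part, use $\beta=q(U_1-U_2)/(N-1)$ and
$$q\big(1-\phi(2)/\phi(1)\big)=\Lambda(\pi/\alpha)\le\Lambda(r)\le\Lambda(\ell)+C\ell^{-3}\log\ell.\qquad∎$$

### 5.2 The upper bound

For a large integer $k$, put
$$g_k(x)=e^{\theta(x-k)}k\sin(\pi x/k),\qquad \bar g_k(x)=\max\{g_k(y):y\in\mathbb Z,\ 0\le y\le x\wedge k\}.$$
On $\{1,\dots,k-1\}$ the function $g_k$ is log-concave and satisfies $Lg_k=-\Lambda(k)g_k$. So $\bar g_k$ equals $g_k$ up to the maximum of $g_k$, which is of order $1$, and is constant afterwards. With $z=(k-x)_+$, this gives
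$$(L+\Lambda(k))\bar g_k\ge c\mathbf 1_{\{x\ge k\}},\qquad \bar g_k(x)\le C(1+z)e^{-\theta z}.$$
Also $\bar g_{k-j}\le e^{\theta j}\bar g_k$, because $k\sin(\pi x/k)$ increases with $k\geq x$.

Define
$$h=\sum_{0\le j\le k/2}e^{-3\theta j/2}\,\bar g_{k-j}.$$
Then $h$ is nondecreasing, $\bar g_k\le h\le C\bar g_k$, and $h(x+1)\le2e^\theta h(x)$ for $x\ge1$. Since $\Lambda(k-j)-\Lambda(k)\le Cjk^{-3}$,
$$(L+\Lambda(k)+Ck^{-3})h\ge ce^{-3\theta z/2}\mathbf 1_{\{z\le k/2\}}.$$
We have $h^2\le Ce^{-3\theta z/2}$ everywhere, and $h^2\le k^{-3}h$ when $z>k/2$. After enlarging $C$,
$$(L+\Lambda(k)+Ck^{-3})h\ge ch^2.\tag{13}$$

Let $S=\sum_ih(\xi^i)$ and $S_2=\sum_ih(\xi^i)^2$. By (1), $\mathcal LS=\sum_iLh(\xi^i)+\beta(S-h(1))$, and $h(1)\le S/N$. Every relative jump $v$ of $S$ is at least $-1+c$, so $\log(1+v)\ge v-Cv^2$. The squared jumps of $S$, weighted by their rates, sum to at most $CS_2$. Hence (13) gives
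$$\mathcal L\log S\ge\Big(1-\frac1N\Big)\beta-\Lambda(k)-Ck^{-3}+\Big(c-\frac CS\Big)\frac{S_2}S.\tag{14}$$

Take $k=\lfloor\ell\rfloor-k_0$, with $k_0$ a fixed integer. For $x\le\ell/4$ we have $h(x)-h(x-1)\ge cxe^{\theta(x-k)}$. So on the event (8),
$$S=\sum_{x\geq 1}T_x\big(h(x)-h(x-1)\big)\ge cNe^{-\theta k}\sum_{x\le\ell/4}x^2\ge c'e^{\theta k_0}.$$
If $k_0$ is large enough, the last term of (14) is nonnegative on this event. It is always at least $-C$. Since $\log S$ is bounded, $\mathbb E\,\mathcal L\log S=0$. We conclude that
$$\mathbb E\beta\le\Lambda(\ell)+C\ell^{-3}.$$

### 5.3 The lower bound

We integrate a truncated sine weight over all its translates. A sine weight fails to be a supersolution at the back end of its window. After integration over the translates, this defect costs only $O(e^{-\theta\ell})$ per particle, wherever the particle is. The total cost is $O(Ne^{-\theta\ell})=O(\ell^{-3})$.

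Let
$$f(z)=\ell\sin(\pi z/\ell)+\ell^{-2}z(\ell-z)\quad(0\le z\le\ell),\qquad f(z)=0\quad(z>\ell).$$
On $(0,\ell)$ we have $|f'|\le4$, and concavity gives
$$-\frac{f(z)}{\ell-z}\le f'(z)\le\frac{f(z)}z.\tag{15}$$
Write $\Delta f(z)=f(z+1)+f(z-1)-2f(z)$ and
$$\lambda'=\lambda_*+(1-1/\ell)(\Lambda(\ell)-\lambda_*)=\Lambda(\ell)-O(\ell^{-3}).$$
On $[0,\ell]$ we have $\ell\sin(\pi z/\ell)\ge(1-1/\ell)f(z)$. Therefore, for all $z\ge1$,
$$\sigma\Delta f-\lambda_*f\le-\lambda'f-2\sigma\ell^{-2}\mathbf 1_{\{z<\ell\}}+C\mathbf 1_{\{|z-\ell|<1\}}.\tag{16}$$

Put $z_0=2/\theta$. Let $\omega(z)=e^{-\theta z}f(z)$ for $z\ge z_0$, and $\omega(z)=\omega(z_0)$ for $z\le z_0$. By (15), $\omega$ is nonincreasing, and $\omega'\le-\theta\omega/2$ almost everywhere on $[z_0,\infty)$. Put $\zeta=\omega(z_0+1)\asymp1$, and define
$$S_b=\sum_i\omega(b-\xi^i),\qquad F(\xi)=\int_0^\infty\min(\zeta,S_b)\,db.$$

Let $B=\sup\{b:S_b\ge\zeta\}$. Then $1\le B<\infty$ and $S_B=\zeta$. For $b>B$, every $z_i:=b-\xi^i$ exceeds $z_0+1$, and so
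$$\mathcal LS_b\le\beta S_b+\sum_ie^{-\theta z_i}(\sigma\Delta f-\lambda_*f)(z_i).$$
For $b\le B$, the integrand of $F$ is already maximal. For $b>B$, its increment is at most that of $S_b$. Thus $\mathcal LF\le\int_B^\infty\mathcal LS_b\,db$, and (16) gives
$$\mathcal LF\le DI-2\sigma\ell^{-2}H+CNe^{-\theta\ell},\tag{17}$$
where
$$D=\beta-\lambda',\qquad I=\int_B^\infty S_b\,db,\qquad H=\int_B^\infty\sum_ie^{-\theta z_i}\mathbf 1_{\{z_i<\ell\}}\,db.$$

It remains to remove the random factor $I$. From $\zeta=-\int_B^\infty\partial_bS_b\,db$ we get $\theta I\le2\zeta$ and
$$\theta I=\zeta+\int_B^\infty\sum_ie^{-\theta z_i}f'(z_i)\,db.$$
Let $d=\theta^{-1}\log\ell$. By (15), $f'\ge-f/d-4\cdot\mathbf 1_{\{z>\ell-d\}}$. Also $Ne^{-\theta(\ell-d)}=O(\ell^{-2})$. Together with $f'\le4$, this yields
$$\zeta-\frac C{\log\ell}\le\theta I\le\zeta+4H.$$

On the event (8) we have $D\le C\ell^{-3}\log\ell$, so $4D_+H$ is absorbed by the negative term in (17). Off this event we use $\theta I\le2\zeta$. In all cases,
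$$\theta\,\mathcal LF\le\zeta D+\frac{C}{\log\ell}\,D_-+C\ell^{-3}+C\mathbf 1_{\{(8)\text{ fails}\}}.$$
The right side is bounded, so its mean is nonnegative by (2). By Lemma 6,
$$\mathbb ED_-=\mathbb ED_+-\mathbb ED\le C\ell^{-3}\log\ell-\mathbb ED.$$
Therefore $(\zeta-C/\log\ell)\,\mathbb ED\ge-C\ell^{-3}$. This gives $\mathbb E\beta\ge\Lambda(\ell)-C\ell^{-3}$ and proves Theorem 3. ∎

## 6. Proof of Theorem 4

For $k\geq 1$ let $a_k=4^{(k!)^2}$ and $N_k=2^{k+3}\sqrt{a_k}$. On $E=\{1,2,\dots\}$ take
$$Q(x,x-1)=x\ \ (x\ge2),\qquad Q(1,a_k)=1/N_k,\qquad\kappa=\mathbf 1_{\{1\}}.$$
This is a linear death process in which the last individual occasionally has a very large litter. It is irreducible and non-explosive, and $s_\infty\equiv1$.

For $0<\gamma<1$, concavity gives $Lx^\gamma\le-\gamma x^\gamma$ for $x\ge2$. For $\gamma=1/2$ this also holds at $x=1$, so $\lambda_*\ge1/2$. On the other hand, $\mathbb P_1(\tau>\log a_k)\ge c/N_k$. Hence $\lambda_*=1/2$, and (FKMP) holds.

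Fix a large $k$ and write
$$N=N_k,\qquad a=a_k,\qquad t=\log a,\qquad\Gamma_s=\int_0^s(m_u(1)-1/N)_+\,du.$$
Constants below do not depend on $k$.

**Step 1: in stationarity, $\mathbb E\Gamma_t\ge\log N-C$.** Choose $\gamma$ with $a^\gamma=N/8$, that is, $\gamma=\frac12+k\log2/t$. Then
$$\sum_{j\le k}a_j^\gamma/N_j\le(1+2^{1/k})/8\le1-\gamma.$$
So $Lx^\gamma\le-\gamma x^\gamma$ everywhere if the jumps to $a_j$ with $j>k$ are omitted. Such a jump multiplies $S=\sum_i(\xi^i)^\gamma$ by at most $a_j$. By (1) and concavity of the logarithm,
$$\mathcal L\log S\le-\gamma+\frac N{N-1}m(1)+N\sum_{j>k}\frac{\log a_j}{N_j}.$$
The last term is $o(1/t)$. By (2), $\lambda_Nt\ge\log N-C$. Since $t/N\to0$, the claim follows.

**Step 2: one litter produces a large family.** Suppose a particle starts at $a$. We claim that for $W\subset E$ and $u,\varepsilon>0$,
$$\mathbb P\big(Nm_u(W)\le\varepsilon e^{\Gamma_u}\big)\le e\,\big(\varepsilon+1-P_u\mathbf 1_W(a)\big).\tag{18}$$
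Put
$$w_s=(1+\varepsilon e^{\Gamma_s})^{-1},\qquad \psi_i=w_s\,P_{u-s}\mathbf 1_W(\xi_s^i),\qquad Z_s=\prod_i(1-\psi_i).$$
The drift of $Z_s$ is
$$Z_s\sum_j\psi_j\Big[\dot\Gamma_s\,\frac{1-w_s}{1-\psi_j}-\frac1{N-1}\sum_{i\ne j}\frac{\kappa(\xi^i)}{1-\psi_i}\Big].$$
It is nonpositive, because $\psi_j\le w_s$ and $\sum_{i\ne j}\kappa(\xi^i)\ge N\dot\Gamma_s$. Hence $\mathbb EZ_u\le Z_0\le\varepsilon+1-P_u\mathbf 1_W(a)$. Since $Z_u\ge\exp(-Nm_u(W)e^{-\Gamma_u}/\varepsilon)$, Markov's inequality gives (18).

**Step 3: in stationarity, $\mathbb E|\Gamma_t-\log N|\le C$.** For $0\le y<t$, apply (18) with $W=E$, $u=t-y$ and $\varepsilon=e^{-y}$. We have
$$\mathbb P_a(\tau\le t-y)\le(1-e^y/a)^a\le\exp(-e^y).$$
Since $\dot\Gamma\le1$, it follows that $\mathbb P(\Gamma_t\ge\log N+2y)\le Ce^{-y}$ for all $y\geq 0$, whenever a particle starts at $a$.

In the stationary system, let $\rho$ be the first time a particle makes the ordinary jump $1\to a$. Such jumps have intensity $m_s(1)$, so $\mathbb E\Gamma_\rho\le1$. Since $\Gamma_t\le\Gamma_{\rho+t}$, the strong Markov property gives $\mathbb E(\Gamma_t-\log N)_+\le C$. Together with Step 1, this proves the claim.

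**Step 4: conclusion.** Suppose that along a subsequence, $m^{N_k}$ converges in law to a measure $\mu$ that is almost surely a QSD. By Theorem 1(b) its rate is $1/2$, so $\mu(1)=1/2$. The equation $\mu L=-\mu/2$ gives $(x+1)\mu(x+1)\le(x-\frac12)\mu(x)$ for $x\ge2$. Hence
$$\mu(x)\le Cx^{-3/2}.\tag{19}$$

Fix a large number $A$; constants below do not depend on it. Since $\mathbb E|m^N(1)-1/2|\to0$, we have $\Gamma_t-\Gamma_{t-A}\to A/2$ in probability. For the same reason,
$$\mathbb P(\rho\le1)=\mathbb E\int_0^{\rho\wedge1}m_s(1)\,ds\ge\tfrac12\mathbb P(\rho>1)-o(1),$$
so $\mathbb P(\rho\le1)\ge1/3-o(1)$.

On $\{\rho\le1\}$, apply (18) at time $\rho$ with
$$u=t-A-\rho,\qquad\varepsilon=\tfrac1{10},\qquad W=\{x:|x-y|\le y^{2/3}\},\quad\text{where } y=e^{A+\rho}.$$
Until it hits $1$, the chain started from $a$ is a pure death process. At time $u$ that process is binomial with mean $y$. Chebyshev's inequality gives $1-P_u\mathbf 1_W(a)\le e^{-A/3}$, so the right side of (18) is at most $1/2$. Thus, with probability at least $1/6-o(1)$,
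$$\rho\le1\qquad\text{and}\qquad e^{\Gamma_{t-A}-\Gamma_\rho}\le10\,Nm_{t-A}(W).$$

By (19) and stationarity, with probability tending to $1$ we have $m_{t-A}(x)\le2Cx^{-3/2}$ for all $x\le2e^{A+1}$. In that case $m_{t-A}(W)\le C'e^{-5A/6}$. Therefore, with probability at least $1/6-o(1)$,
$$\Gamma_t\le\log N-\frac{5A}6+\frac A2+C=\log N-\frac A3+C.$$
For large $A$ this contradicts Step 3. ∎
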